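# An $n^{2-\Omega(1/\sqrt d)}$ Time Exact Algorithm for RMS Matching in $d$ Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** An RMS matching of two $n$-point sets in $\mathbb R^d$ minimizes the sum of squared edge lengths, and its cost determines their 2-Wasserstein distance. Exact geometric matching algorithms are built on nearest neighbor searching, where even finding one bichromatic closest pair has had exponent $2-\Theta(1/d)$ since 1991. For polynomially bounded integer coordinates, we compute an optimal RMS matching in $n^{2-\Omega(1/\sqrt d)}$ time. The same bound holds for Euclidean matching with inverse-polynomial error, and for the exact bichromatic closest pair, diameter and Euclidean minimum spanning tree. The order $1/\sqrt d$ cannot be improved without improving the exponent of Hopcroft's problem.

The main tool is a theorem on matrices of rank $D$ with non-negative entries. Such a matrix can be approximated entrywise, within a constant factor, by weighted bicliques of total size $n^{2-\Omega(1/\sqrt D)}$, even when its entries span a polynomial range.

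## 1 Introduction

Let $A$ and $B$ be multisets of $n$ points in $\{0,\dots,\Delta\}^d$, where $d$ is fixed. Give each edge $(a,b)\in A\times B$ the cost $c(a,b)=\|a-b\|^p$, and ask for a perfect matching of least total cost. The case $p=1$ is *Euclidean bipartite matching*. The case $p=2$ is *RMS matching*, which yields the 2-Wasserstein distance between the empirical distributions of $A$ and $B$. We study how the exponent of $n$ in the running time depends on $d$.

**Previous Results.** Lahn and Raghvendra [14] gave an $\tilde O(n^{5/4})$ time $(1+\varepsilon)$-approximation for RMS matching in the plane. They singled out higher dimensions and exact algorithms as open problems. For approximation, a well-separated pair decomposition combined with almost-linear time minimum-cost flow [5, 8] now gives $n^{1+o(1)}\varepsilon^{-O(d)}$ time. This does not help when $\varepsilon$ is small enough to identify the optimum.

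Exact geometric algorithms run the Hungarian method or Gabow–Tarjan scaling [9] on a dynamic weighted nearest neighbor structure [2, 19, 20]. For integer costs, $\tilde O(n^{3/2})$ operations on the structure suffice [19]. In $\mathbb R^d$ one operation takes about $n^{1-2/(\lceil d/2\rceil+1)}$ time [3], so in high dimensions it is faster to solve a flow problem on the complete graph in $n^{2+o(1)}$ time. Better bounds are known for histograms on a grid [12].

Reducing the number of operations would not remove the obstacle. Finding a single bichromatic closest pair takes $n^{2-2/(\lceil d/2\rceil+1)+o(1)}$ time by the algorithm of Agarwal, Edelsbrunner, Schwarzkopf and Welzl [1], which improved on Yao [23]. We know of no published bound with exponent $2-\omega(1/d)$ for this problem, even for $O(\log n)$-bit coordinates. Closest pair reduces to exact Euclidean matching [17], and under SETH its exponent must tend to $2$ as $d$ grows [18].

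**Our Results:** Put $\rho_d=1/(9\sqrt{d+3})$.

**Theorem 1.1.** *Fix $d\ge1$ and $\eta>0$. With high probability:*

*(a) an optimal RMS matching can be computed in $O(n^{2-\rho_d+\eta}\Delta^\eta)$ time;*

*(b) for $0<\varepsilon\le1$, a perfect matching whose Euclidean cost is within $\varepsilon$ of the optimum can be computed in $O(n^{2-\rho_d+\eta}(\Delta/\varepsilon)^\eta)$ time.*

When $\Delta$ and $1/\varepsilon$ are polynomial in $n$, both bounds are $O(n^{2-1/(10\sqrt{d+3})})$. Nothing is assumed about the distribution of the points.

**Theorem 1.2.** *Within the time bound of Theorem 1.1(a), one can compute with high probability an exact bichromatic closest pair, the exact diameter, and a Euclidean minimum spanning tree of $n$ points in $\{0,\dots,\Delta\}^d$.*

*Hopcroft's problem* asks whether two sets of $n$ vectors in $\mathbb Z^k$ contain an orthogonal pair. Its best known exponent is $2-\Theta(1/k)$ [7].

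**Theorem 1.3.** *Hopcroft's problem in $\mathbb Z^k$ reduces in linear time to exact RMS matching in dimension $k^2+1$, with a polynomial increase in the coordinates. An exponent $2-\omega(1/\sqrt d)$ for RMS matching would therefore give an exponent $2-\omega(1/k)$ for Hopcroft's problem.*

The improvement is asymptotic in $d$. We have not optimized the constant $9$, and our exponent is smaller than that of [1] once $d\ge1300$. The constant factors come from a compactness argument and are not explicit. Below, $\tilde O(\cdot)$ hides factors polylogarithmic in $n\Delta/\varepsilon$, including the cost of arithmetic.

**Basics of Matching:** Dual weights $u(\cdot)$ on $A\cup B$ are *feasible* if every *slack*
$$r(a,b)=c(a,b)-u(a)-u(b)$$
is non-negative. For a perfect matching $M$ we have $c(M)=r(M)+\sum_v u(v)$. The *gap* of $u$ is $g=\mathrm{OPT}-\sum_v u(v)$, which equals $\min_M r(M)$.

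## 2 Overview of our Approach

**Matching from Approximate Slacks:** Suppose a sparse network approximates every slack within a constant factor. Optimal potentials for a flow in that network then close a constant fraction of the gap. This is in the spirit of cost scaling [9] and of Zuzic's boosting for transshipment [24]. Running minimum-cost flow on a biclique cover follows Cabello, Cheng, Cheong and Knauer [6]. For $p=2$, the slacks form a non-negative matrix of rank $d+2$, so our task is to approximate such a matrix by few bicliques.

**Our Algorithm:** We recursively cover the small entries of the matrix by constantly many submatrices. Progress is measured by the potential
$$(\text{number of entries})^{1-\rho}\,(\text{largest entry})^\eta .$$
Each step is chosen by solving a linear program of constant size. Most of the paper proves that, for rank $D$ and $\rho=1/(9\sqrt D)$, some step always halves the potential.

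Otherwise, duality and compactness produce a random orthogonal pair $(a,b)$ whose members reveal very little about each other. Call the space orthogonal to all possible partners of $b$ its *tangent space*, and let $m$ be its dimension.

- If $m>\sqrt D$, the tangent spaces of $O(\sqrt D)$ partners of $a$ determine a non-trivial function of $a$.
- If $m\le\sqrt D$, non-negativity lets us replace comparisons in $\mathbb R^D$, locally, by comparisons of linear forms on $\mathbb R^m$.

In both cases one member reveals an $\Omega(1/\sqrt D)$ fraction of the entropy of some function of the other, which is a contradiction. Adding up tangent spaces is suggested by Terracini's lemma and by Perles's bound for neighborly embeddings; see [13].

**Comparison with [11, 15]:** A square root of the rank also appears in Lovett's bound for the log-rank problem [15], and in the bounds of Hunter, Milojević, Sudakov and Tomon for zero submatrices [11]. Those bounds deteriorate as the non-zero entries spread out. Slacks span a polynomial range, and our exponent does not depend on the degree of that polynomial.

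**Extensions and Open Problems:** It remains open to replace $\Delta^\eta$ by a power of $\log\Delta$, to obtain explicit constants, and to treat exponents $p$ other than $1$ and $2$.

**Organization:** Section 3 defines the approximate slacks and states the theorem that constructs them. Section 4 uses it to prove Theorems 1.1 and 1.2. Section 5 builds the data structure from a cover lemma, whose proof occupies Section 6. Section 7 proves Theorem 1.3.

## 3 Our Distance Function

Let $F:A\times B\to[0,\infty)$. A *$K$-sketch* of $F$ is a list of triples $(A_i,B_i,s_i)$, with non-empty $A_i\subseteq A$ and $B_i\subseteq B$, such that:

- **(S1)** $F(a,b)\le s_i$ for all $(a,b)\in A_i\times B_i$.
- **(S2)** Every pair $(a,b)$ lies in some $A_i\times B_i$ with $s_i\le K\max\{F(a,b),1\}$.

Its *size* is $\sum_i(|A_i|+|B_i|)$. It defines the distance $d_S(a,b)=\min\{s_i:(a,b)\in A_i\times B_i\}$, which satisfies $F\le d_S\le K(F+1)$.

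**Theorem 3.1.** *Fix $D\ge1$ and $\eta>0$, and put $\rho=1/(9\sqrt D)$. There is a constant $K$ with the following property. Let $A,B$ be multisets of at most $n$ rational vectors in $\mathbb R^D$ with $0\le\langle a,b\rangle\le R$ on $A\times B$, where $R\ge1$. A $K$-sketch of $\langle a,b\rangle$ can be computed with probability at least $1-\gamma$ in $O(n^{2-\rho}R^\eta\log(n/\gamma))$ arithmetic operations.*

We prove this in Sections 5 and 6. It applies to slacks as follows.

**Lemma 3.2.** *Let $p\in\{1,2\}$, and let $u$ be feasible rational dual weights with all slacks at most $R$, where $R\ge1$. For an integer constant $K$, a $K$-sketch of $r$ with integer values $s_i$ can be computed with high probability in $\tilde O(n^{2-\rho_d}R^{2\eta})$ time.*

*Proof.* Rounding the $s_i$ up only changes $K$. For $p=2$, the slack is an inner product in dimension $d+2$.

For $p=1$, write $\zeta=u(a)+u(b)$. Both $\|a-b\|^2+\zeta^2$ and $\|a-b\|^2-\zeta^2$ are inner products in dimension $d+3$. A search tree on the dual weights splits any biclique by the sign of $\zeta$, at the price of a factor $O(\log n)$ in size.

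On bicliques with $\zeta\le0$, the function $2(\|a-b\|^2+\zeta^2)$ lies between $r^2$ and $2r^2$. We sketch it and take square roots.

Pairs with $\zeta>0$ consist of distinct points. For each dyadic $\ell\ge1/2$, take the pairs of non-adjacent grid cells of side $\ell$ whose parents are equal or adjacent. These bicliques cover all pairs of distinct points and have total size $O(n\log(2\Delta))$. On each of them $\ell\le\|a-b\|\le4\sqrt d\,\ell$. On the parts with $\zeta>0$ we sketch
$$\frac{\|a-b\|^2-\zeta^2}{\ell}=r\cdot\frac{\|a-b\|+\zeta}{\ell}\in[r,\,8\sqrt d\,r].$$
The biclique sizes $n_i$ sum to $\tilde O(n)$, so $\sum_i n_i^{2-\rho_d}=\tilde O(n^{2-\rho_d})$. ∎

## 4 Algorithm

We use the following result of van den Brand et al. [5, Theorem 1.1]. Consider a graph with $E$ arcs, integral demands and capacities at most $U$, and integral costs at most $C$ in absolute value. A minimum-cost flow in it can be computed in $E^{1+o(1)}\log U\log C$ time.

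Let $K$ be the constant of Lemma 3.2, and set $\varepsilon=1$ if $p=2$. Multiply all coordinates by $\lfloor K(K+2)n/\varepsilon\rfloor+1$. Let $\Gamma=(n\Delta/\varepsilon)^{O(1)}$ bound the scaled costs. Start with $u=0$ and execute $\lceil K\ln\Gamma\rceil+1$ phases, each with three steps.

1. Compute a sketch of the slacks. For each triple, create a vertex with an arc of cost $s_i$ from every point of $A_i$ and an arc of cost $0$ to every point of $B_i$.
2. Compute a minimum-cost flow that sends one unit out of each point of $A$ and one unit into each point of $B$. It decomposes into a perfect matching $M$ that minimizes $d_S(M)$. Also compute integers $\alpha(\cdot)$ with $\alpha(a)+\alpha(b)\le d_S(a,b)$ for all pairs and $\sum_v\alpha(v)=d_S(M)$.
3. Add $\alpha(a)/K-1$ to each $u(a)$, and add $\alpha(b)/K$ to each $u(b)$.

The output is the matching of the last phase.

To obtain $\alpha$, join a new root by arcs of cost $0$ to every vertex of the residual graph, and let $\phi$ be the distance from the root. Take $\alpha=-\phi$ on $A$ and $\alpha=\phi$ on $B$. The distances come from a second flow computation that sends one unit from the root to every vertex. The arcs carrying this flow lie on shortest paths and reach every vertex.

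### 4.1 Analysis of the algorithm

**Lemma 4.1.** *A phase preserves feasibility and changes the gap from $g$ to at most $(1-1/K)g+n$. Its matching satisfies $c(M)\le\mathrm{OPT}+K(g+n)$.*

*Proof.* The sum $u(a)+u(b)$ grows by at most $d_S(a,b)/K-1\le r(a,b)$, so feasibility is preserved. From $r\le d_S\le K(r+1)$ we get
$$g\le r(M)\le d_S(M)\le K(g+n).$$
The new gap is $g-d_S(M)/K+n$, and $c(M)-\mathrm{OPT}=r(M)-g$. ∎

*Proof of Theorem 1.1.* Initially $g\le n\Gamma$. Hence $g\le n\Gamma+Kn$ throughout, and $g\le(K+1)n$ before the last phase. The output has error at most $K(K+2)n$, which is less than $\varepsilon$ before scaling. For $p=2$ the costs are integers, so the output is optimal.

To bound a slack $r(a,b)$, let $(a,b')$ and $(a',b)$ be edges of an optimal matching. Then
$$r(a,b)\le r(a,b)+r(a',b')\le r(a,b')+r(a',b)+2\Gamma\le2g+2\Gamma .$$
Thus $R=(n\Delta/\varepsilon)^{O(1)}$. The dual weights are multiples of $1/K$. After shifting them so that one is zero, they have $O(\log(n\Delta/\varepsilon))$ bits.

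Each phase solves two flow problems with $\tilde O(n^{2-\rho_d}R^{2\eta})$ arcs. Replacing $\eta$ by a sufficiently small multiple of itself gives the stated bounds. ∎

### 4.2 Closest pairs

*Proof of Theorem 1.2.* Maintain an integer $\lambda$, initially $0$, such that $h=\min_{a,b}\|a-b\|^2-\lambda$ is non-negative. Use Theorem 3.1 to sketch $2K(\|a-b\|^2-\lambda)$, and let $s$ be the least value $s_i$.

If $s<2K$, any pair in that triple has squared distance $\lambda$ and is a closest pair. Otherwise $h\ge1$ and $2Kh\le s\le2K^2h$. Adding $\lceil s/(2K^2)\rceil$ to $\lambda$ then keeps $h$ non-negative and shrinks it by a factor $1-1/K$. So $O(\log(2\Delta))$ rounds suffice.

For the diameter, use $\lambda-\|a-b\|^2$ and decrease $\lambda$ from $d\Delta^2$. The minimum spanning tree reduces to bichromatic closest pair computations on subsets of the input, with polylogarithmic overhead [1]. ∎

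## 5 Data Structure

This section proves Theorem 3.1, using a lemma whose proof is postponed to Section 6. Write $F_{\max}(A',B')$ for the largest inner product on $A'\times B'$.

### 5.1 Preliminaries

**Lemma 5.1.** *Given non-empty $A'\subseteq A$ and $B'\subseteq B$, one can compute in linear time a number $s$ and vectors $\tilde a,\tilde b$ in the unit ball of $\mathbb R^D$ such that $\langle a,b\rangle=s\langle\tilde a,\tilde b\rangle$ and $F_{\max}\le s\le C_DF_{\max}$. Here $C_D=D^22^D$.*

*Proof.* Choose a basis $a_1,a_2,\dots$ of the span of $A'$ greedily, each time taking the vector of $A'$ farthest from the span of the earlier ones. By back-substitution in the Gram–Schmidt basis, every $a\in A'$ equals $\sum_i\beta_ia_i$ with $|\beta_i|\le2^D$.

Let $s_0=\max_{i,b}\langle a_i,b\rangle$. If $s_0=0$, take $s=0$. Otherwise take $\tilde a=\beta/(D2^D)$, $\tilde b=(\langle a_i,b\rangle)_i/(Ds_0)$ and $s=C_Ds_0$, padding with zeros. ∎

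For an integer $N$, put $\xi=2D/N$. Rounding coordinates toward zero to multiples of $1/N$ keeps vectors in the unit ball and changes their inner products by at most $\xi$.

An *$N$-instance* consists of non-empty sets $X,Y$ of such grid points in the unit ball, with $\langle x,y\rangle\ge-\xi$ on $X\times Y$, and probability measures $\mu$ on $X$ and $\mu'$ on $Y$. A pair is *low* if $\langle x,y\rangle\le2\xi$. A non-empty rectangle $S\times T\subseteq X\times Y$ has weight
$$w(S,T)=\big(\mu(S)\mu'(T)\big)^{1-\rho}\Big(\max_{S\times T}\langle x,y\rangle+2\xi\Big)^\eta .$$
A *fractional cover* assigns numbers $\lambda_{S,T}\ge0$ to the rectangles so that those containing any given low pair sum to at least $1$. Its weight is $\sum\lambda_{S,T}\,w(S,T)$.

**Lemma 5.2 (Cover lemma).** *For all $D$, $\eta>0$ and $w_0>0$, there is an $N$ such that every $N$-instance has a fractional cover of weight at most $w_0$.*

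Fix such an $N$ for $w_0=1/(8C_D^\eta)$.

### 5.2 The BUILD procedure

We call BUILD$(A,B)$. A call BUILD$(A',B')$ does the following.

1. Apply Lemma 5.1 and output $(A',B',s)$. Stop if $s\le1$.
2. Round the vectors $\tilde a,\tilde b$. Let $\mu,\mu'$ be the distributions of the rounded vectors under a uniform choice from $A'$ and $B'$. Find a fractional cover of weight at most $2w_0$. This is a linear program of constant size, and it is enough to know its coefficients within a factor $2$.
3. Independently for each rectangle, with probability $\min\{1,2\lambda_{S,T}\}$, recurse on the points whose rounded vectors lie in $S$ and $T$.

**Efficiency of BUILD.** Give a call the potential
$$\Phi=(|A'||B'|)^{1-\rho}F_{\max}(A',B')^\eta .$$
The child for $S\times T$ has potential at most $C_D^\eta\,w(S,T)\,\Phi$. The expected total potential of the children is therefore at most $4w_0C_D^\eta\Phi=\Phi/2$. So the expected total over all calls is at most $2n^{2-2\rho}R^\eta$.

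A call that does not stop has $F_{\max}>1/C_D$, and hence
$$|A'|+|B'|\le2n^\rho(|A'||B'|)^{1-\rho}=O(n^\rho\Phi).$$
It has $O(1)$ children, so it also pays for those that stop. The expected time is $O(n^{2-\rho}R^\eta)$. In particular, the recursion is finite almost surely.

**Correctness of BUILD.** Property (S1) always holds. Fix a pair $(a,b)$. A call containing it *serves* it if $s\le1$ or $s<\langle a,b\rangle/\xi$. A serving call gives (S2) with $K=\max\{1,1/\xi\}$. In a call that contains the pair but does not serve it, the rounded pair is low.

We show by induction on $h$ that, starting from any call containing the pair, the probability that the calls containing it die out within $h$ levels without serving it is at most $1/2$. For $h=0$ the probability is $0$. In the inductive step it is at most
$$\prod\Big(1-\tfrac12\min\{1,2\lambda_{S,T}\}\Big),$$
taken over the rectangles containing the rounded pair. This is at most $1/2$ if some $2\lambda_{S,T}\ge1$, and at most $1/e$ otherwise. Since the recursion is finite, the pair is served with probability at least $1/2$.

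Abort a run when it exceeds four times the bound on its expected time. Each pair is still served with probability at least $1/4$. The union of $O(\log(n/\gamma))$ independent runs proves Theorem 3.1.

## 6 Proof of the Cover Lemma

### 6.1 Passing to a limit

**Theorem 6.1.** *Let $\eta>0$ and $0<\rho\le1/(9\sqrt D)$. Let $X,Y$ be compact subsets of the unit ball of $\mathbb R^D$ with $\langle x,y\rangle\ge0$ on $X\times Y$, carrying probability measures $\mu,\mu'$. There is no probability measure $\nu$ on $\{(x,y)\in X\times Y:\langle x,y\rangle=0\}$ such that, for some constant $C_*$ and all non-empty Borel sets $S\subseteq X$ and $T\subseteq Y$,*
$$\nu(S\times T)\le C_*\big(\mu(S)\mu'(T)\big)^{1-\rho}\Big(\sup_{S\times T}\langle x,y\rangle\Big)^\eta .\tag{$*$}$$

*Proof of Lemma 5.2 from Theorem 6.1.* We use the duality proof of Frostman's lemma [10]. Suppose that for every $N$ some $N$-instance $(X_N,Y_N,\mu_N,\mu'_N)$ has no cover of weight at most $w_0$. Linear programming duality gives a measure $\nu_N$ on its low pairs, of mass greater than $w_0$, with $\nu_N(S\times T)\le w(S,T)$ for every rectangle. These masses are bounded.

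Along a subsequence, $X_N\to X$ and $Y_N\to Y$ in the Hausdorff metric, and the measures converge weakly to $\mu,\mu',\nu$. Inner products on $X\times Y$ are non-negative. The measure $\nu$ has mass at least $w_0$ and is carried by orthogonal pairs.

For compact $S,T$, apply the inequality for $\nu_N$ to their open $r$-neighborhoods. Let $N\to\infty$ and then $r\to0$. This gives $(*)$ with $C_*=1$, and inner regularity extends it to Borel sets. Normalizing $\nu$ contradicts Theorem 6.1. ∎

For the rest of this section, suppose that $\nu$ exists, and let $(a,b)$ have law $\nu$. Put
$$\rho'=\frac{\rho}{1-\rho}\le\frac1{8\sqrt D},\qquad\eta'=\frac{\eta}{1-\rho}.$$
Any probability measure with bounded density with respect to $\nu$ also satisfies $(*)$, with a larger constant. In particular we may *restrict* $\nu$, meaning that we condition on an event of positive probability. A law *charges* a set if it gives that set positive probability. We write $H$ for entropy and $I$ for mutual information, with natural logarithms.

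### 6.2 Entropy inequalities

The passage from bounds like $(*)$ to information inequalities goes back to Ahlswede and Gács [4]. We need the following form.

**Lemma 6.2.** *Let $T\subseteq Y$ have $p=\Pr[b\in T]>0$. Suppose that, given $b\in T$, almost surely $\langle a,y\rangle\le s$ for all $y\in T$. Then $s>0$, and the relative entropy $\mathcal E(T)$ of the law of $a$ given $b\in T$, with respect to $\mu$, satisfies*
$$\mathcal E(T)\le\rho'\log\frac1p+\log\frac{\mu'(T)}p+\eta'\log s+C,$$
*where $C$ depends only on $C_*$ and $\rho$.*

*Proof.* Let $S_0=\{x\in X:\langle x,y\rangle\le s\text{ for all }y\in T\}$. By $(*)$, we have $s>0$, and the conditional law has a density $f$ with respect to $\mu$.

Let $S=S_0\cap\{f>\lambda\}$ and $\theta=\Pr[a\in S\mid b\in T]$. Then $\mu(S)\le\theta/\lambda$, so $(*)$ gives
$$\theta p\le C_*(\theta/\lambda)^{1-\rho}\mu'(T)^{1-\rho}s^\eta .$$
Hence $\theta^\rho\le C_*(\lambda_0/\lambda)^{1-\rho}$, where $\lambda_0=(\mu'(T)/p)\,p^{-\rho'}s^{\eta'}$. Thus $\log(f(a)/\lambda_0)$ has an exponential upper tail, and its expectation is at most $C$. ∎

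Let $V$ be a function of $b$ with finitely many values, whose level sets $T$ have probabilities $p_T$. We have $I(V;a)=\sum p_T\mathcal E(T)-\mathcal E(Y)$. Also $\mathcal E(Y)\ge0$ and $\sum p_T\log(\mu'(T)/p_T)\le0$. Taking $s=1$ gives
$$I(V;a)\le\rho'H(V)+C.\tag{1}$$
The same inequality holds with $a$ and $b$ exchanged.

### 6.3 Tangent spaces

**Lemma 6.3.** *Let $w$ be a random vector and $V$ a random variable, both functions of $(a,b)$. After a restriction, there are an integer $k$ and a measurable family of $k$-dimensional subspaces $L(V)$ with two properties. Almost surely $w\in L(V)$, and the law of $w$ given $V$ charges no subspace of dimension less than $k$. Both properties survive further restrictions.*

*Proof.* Let $w,w_1,w_2,\dots$ be independent and identically distributed given $V$. Let $k$ be least such that $\Pr[w\in\operatorname{span}(w_1,\dots,w_k)]>0$. It is finite by exchangeability.

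Suppose a conditional law charges a subspace of dimension less than $k$, and take one of least dimension $k'$. With positive probability, $w_1,\dots,w_{k'}$ span it and $w$ lies in it. By minimality of $k$, this happens only for a null set of $V$.

Write $w_i$ as a function of $V$ and an independent uniform variable. By Fubini's theorem, we can fix these uniform variables so that $L(V)=\operatorname{span}(w_1,\dots,w_k)$ contains $w$ with positive probability. Restrict to this event. Any restriction replaces conditional laws by absolutely continuous ones, which proves the last claim. ∎

First apply the lemma to $w=a$ with $V$ constant. The subspace $L$ is non-zero by $(*)$. Replace $\mathbb R^D$ by $L$, replace $X$ by $X\cap L$ with $\mu$ renormalized, and project $Y$ onto $L$. The hypotheses of Theorem 6.1 persist. So we may assume:

**(A1)** The law of $a$ charges no proper subspace of $\mathbb R^D$.

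Next apply the lemma to $w=a$ and $V=b$.

**(A2)** Almost surely $a$ lies in a subspace $W_b$ of fixed dimension, and the law of $a$ given $b$ charges no proper subspace of $W_b$.

The *tangent space* of $b$ is $O_b=W_b^\perp$. Let $m$ be its dimension. By (A2), $b\in O_b$ almost surely. We have $m<D$ by (A1). We also have $m\ge1$, since $b=0$ would contradict $(*)$. We now rule out every value of $m$.

### 6.4 Large tangent spaces

Suppose $m>\sqrt D$. We measure the distance between subspaces by the distance between their orthogonal projectors.

Apply Lemma 6.3 with $V=a$, taking for $w$ the vector of monomials of degree at most $D$ in the entries of the projector onto $O_b$. Given $a$, let $O,O_1,O_2,\dots$ be independent copies of $O_b$, and put $S_j=O_1+\dots+O_j$.

The dimension of $S_j$ is determined by minors that are multilinear in the corresponding vectors $w_1,\dots,w_j$. A multilinear form on $L(a)^j$ either vanishes identically or is almost surely non-zero. To see this, start from a point where it is non-zero and replace the arguments by random ones, one at a time.

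So $\dim S_j$ is almost surely a function of $a$. After a restriction it is constant for each $j\le3\sqrt D+1$.

The increments $\delta_j=\dim S_j-\dim S_{j-1}=m-\dim(O\cap S_{j-1})$ are non-increasing, and they sum to at most $D$. Hence $\delta_j\le\sqrt D$ for $j\ge\sqrt D$. They are integers, so there is a $J\le2\sqrt D+1$ with
$$\delta_J=\delta_{J+1}=:\delta\le\sqrt D .$$

Call a tuple of subspaces $(Z;O_1,\dots,O_J)$, with each $O_i$ of dimension $m$, *rigid* if:

- **(R1)** $\dim(O_i\cap Z)=m-\delta$ for every $i$.
- **(R2)** Any $J-1$ of the $O_i$ span a space of dimension $\dim Z+(J-1)\delta$, and all $J$ of them span a space of dimension $\dim Z+J\delta$.

Condition (R1) already implies the upper bounds in (R2). Rank is lower semicontinuous, so a tuple that satisfies (R1) and is close to a rigid tuple is itself rigid.

**Lemma 6.4.** *Every rigid tuple satisfies*
$$Z=\sum_i\Big(O_i\cap\sum_{i'\ne i}O_{i'}\Big).\tag{2}$$
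*Among rigid tuples, $Z$ is a locally Lipschitz function of $(O_1,\dots,O_J)$.*

*Proof.* By (R1) and (R2), the sum of any $J-1$ of the $O_i$ contains $Z$, and the $O_i$ are independent modulo $Z$. So the $i$-th term of (2) equals $O_i\cap Z$. Let $Z'\subseteq Z$ be the sum of these terms. Each $O_i$ has dimension $\delta$ modulo $Z'$, so $\dim\sum O_i\le\dim Z'+J\delta$. Hence $Z'=Z$.

All sums and intersections in (2) have fixed dimensions. They are therefore locally Lipschitz, because the pseudo-inverse is locally Lipschitz on matrices of fixed rank [21]. ∎

**Lemma 6.5.** *There is a subspace $Z(a)$, of fixed dimension and with a non-atomic law, such that $(Z(a);O_1,\dots,O_J)$ is almost surely rigid.*

*Proof.* Fix $a$. Since $\delta_J=\delta_{J+1}$, almost surely $O\cap S_{J-1}=O\cap S_J$. By symmetry, replacing one of $O_1,\dots,O_{J-1}$ by a fresh copy does not change $O\cap S_{J-1}$. Replacing them all shows that this intersection is almost surely a function of $O$ alone.

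Let $Z=Z(a)$ be the smallest subspace that contains this function of $O$ almost surely. Fubini's theorem gives $Z\subseteq S_{J-1}$ almost surely. Therefore $O\cap Z=O\cap S_{J-1}$, which proves (R1).

We also have $O_J\cap S_{J-1}\subseteq Z\subseteq S_{J-1}$. By symmetry, $O_1,\dots,O_J$ are independent modulo $Z$, and any $J-1$ of them span a space containing $Z$. This proves (R2). Formula (2) shows that $Z(a)$ is measurable.

Finally, $Z(a)\ne\{0\}$ because $m>\delta$, and $a\perp Z(a)$ because $a\perp O_i$ for every $i$. An atom of $Z(a)$ would contradict (A1). ∎

Choose a rigid tuple in the support of the law of $(Z(a);O_1,\dots,O_J)$. Take small balls $\mathcal N_0,\mathcal N_1,\dots,\mathcal N_J$ around its entries. We choose them so that on slightly larger balls (R1) implies rigidity, and the Lipschitz bound of Lemma 6.4 holds.

For some $p>0$, the set
$$X'=\{a:\ Z(a)\in\mathcal N_0\text{ and }\Pr[O_b\in\mathcal N_i\mid a]\ge p\text{ for }i=1,\dots,J\}$$
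has positive probability. Define $\nu_i$ by drawing $a$ conditioned on $X'$, and then drawing $b$ given $a$ conditioned on $O_b\in\mathcal N_i$. Each $\nu_i$ has bounded density with respect to $\nu$, so it satisfies (1). All the $\nu_i$ give $a$ the same law.

For small $r$, let $U$ be the grid cube of side $r$ that contains the projector onto $Z(a)$. Draw $U$. Then, independently for each $i$, draw $(a_i,b_i)$ from $\nu_i$ conditioned on $U$.

We claim that $b_1,\dots,b_J$ determine $U$ up to $O(1)$ possibilities, uniformly in $r$. For each $i$, an orthogonal map within $O(r)$ of the identity takes $Z(a_i)$ to $Z(a_1)$. It takes $O_{b_i}$ to a subspace $O_i^\sharp$ at distance $O(r)$ from $O_{b_i}$. The tuple $(Z(a_1);O_1^\sharp,\dots,O_J^\sharp)$ satisfies (R1), so it is rigid. By Lemma 6.4, two outcomes with the same $b_1,\dots,b_J$ have values of $Z(a_1)$ within $O(r)$ of each other. This proves the claim.

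The $b_i$ are independent given $U$. Using (1),
$$H(U)\le I(U;b_1,\dots,b_J)+O(1)\le\sum_iI(U;b_i)+O(1)\le J\rho'H(U)+O(1).$$
Here $J\rho'\le3/8$, so $H(U)$ is bounded as $r\to0$. But $H(U)\to\infty$, because $Z(a)$ is non-atomic. Hence $m>\sqrt D$ is impossible.

### 6.5 Small tangent spaces

Suppose $m\le\sqrt D$, so that $m\rho'\le1/8$. Put $D'=D-m$.

**Local coordinates.** By Lusin's theorem, there is a compact set $Y_0$ of positive probability with these properties:

- The subspace $W_b$, and the law of $a$ given $b$ in the weak topology, are continuous on $Y_0$.
- Property (A2) and the relation $b\in O_b$ hold at every point of $Y_0$.
- The density of $b$ with respect to $\mu'$ is bounded below on $Y_0$.

Choose $b_0\in Y_0$ all of whose neighborhoods in $Y_0$ have positive probability. Put $W=W_{b_0}$, and write vectors as $x=(x',x'')\in W\times W^\perp$.

For $b$ near $b_0$, we have $O_b=\{(L_bz,z):z\in W^\perp\}$ for a linear map $L_b$. Define $v(b,y)=y'-L_by''$. Then
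$$v(b,b)=0,\qquad\langle x,y\rangle=\langle x',v(b,y)\rangle\quad\text{for all }x\in W_b.\tag{3}$$

Let $\pi_b$ be the law of $a'$ given $b$, and put $\pi=\pi_{b_0}$. This law charges no proper subspace of $W$. By compactness, there is $\kappa\ge1$ such that the $(2/\kappa)$-neighborhood of every proper subspace has $\pi$-measure at most $1/32$.

Let $\Lambda\ge\kappa$ be a parameter that will tend to infinity. **No constant below depends on $\Lambda$.**

Partition the unit ball of $W$ into finitely many *boxes* of diameter at most $1/\Lambda$ with $\pi$-null boundaries. Choose a point $c_k$ in each box $k$. Let $Y_\Lambda$ be a neighborhood of $b_0$ in $Y_0$ on which $L_b$ is defined and $\sum_k|\pi_b(k)-\pi(k)|\le1/32$. Then:

**(A3)** For every proper subspace of $W$, the boxes that come within $1/\kappa$ of it have $\pi$-measure at most $1/32$. They have $\pi_b$-measure at most $1/16$ for every $b\in Y_\Lambda$.

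**An extremal set.** The *spread* of $T\subseteq Y_\Lambda$ is
$$t(T)=\sup\{\|v(b,y)\|:b,y\in T\}.$$
By (3), Lemma 6.2 applies to $T$ with $s=t(T)$. The density bound controls $\mu'(T)/\Pr[b\in T]$. Hence
$$\Psi(T)=\mathcal E(T)-\rho'\log\frac1{\Pr[b\in T]}+\eta'\log\frac1{t(T)}$$
is finite and bounded above on the subsets of $Y_\Lambda$ of positive probability.

Choose $P\subseteq Y_\Lambda$ with $\Psi(P)\ge\sup\Psi-1$. Put $t=t(P)$ and $\tau=t/\Lambda$, and let $\sigma$ be the law of $b$ given $b\in P$. A subset of $P$ is *flat* if its spread is at most $\tau$.

**Lemma 6.6.** *Let $Q\subseteq P$ have $\sigma(Q)\ge\theta$. Let $V$ be a partition of $Q$ into $N$ sets of spread at most $t_1\le t$. Conditioned on $b\in Q$,*
$$I(V;a)+\eta'\log(t/t_1)\le\rho'\log N+2/\theta .$$

*Proof.* Add the part $P\setminus Q$ to obtain a partition $V^+$ of $P$, with parts $T_i$. Conditioned on $b\in P$,
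$$I(V^+;a)-\rho'H(V^+)+\eta'\sum_i\sigma(T_i)\log\frac t{t(T_i)}=\sum_i\sigma(T_i)\Psi(T_i)-\Psi(P)\le1 .$$
Now $I(V^+;a)\ge\sigma(Q)\,I(V;a\mid b\in Q)$ and $H(V^+)\le\log2+\sigma(Q)\log N$. Divide by $\sigma(Q)$. ∎

**Lemma 6.7.** *For $\lambda\ge1$, a set $T\subseteq P$ of spread at most $\lambda\tau$ splits into at most $(1+8\lambda)^{D^2}$ flat sets.*

*Proof.* The maps $L_b$ lie in a vector space of dimension at most $D^2$. In the seminorm $\sup_{y\in T}\|Ly''\|$, those with $b\in T$ form a set of diameter at most $2\lambda\tau$. Cover it by $(1+8\lambda)^{D^2}$ balls of radius $\tau/2$. If $L_b$ and $L_y$ lie in the same ball, then $\|v(b,y)\|=\|(L_y-L_b)y''\|\le\tau$. ∎

Let $N(\theta)$ be the least number of flat sets whose union has $\sigma$-measure at least $\theta$. The last two lemmas give
$$N(1)\le(1+8\Lambda)^{D^2},\qquad\rho'\log N(\theta)\ge\eta'\log\Lambda-2/\theta .\tag{4}$$

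The next lemma uses the following form of the cutting lemma [7; 16, Theorem 6.5.3]. Take any measure of mass at most $1$ on the hyperplanes of $\mathbb R^m$, and any $r\ge1$. Then $\mathbb R^m$ can be covered by $O(r^m)$ closed, possibly unbounded, full-dimensional simplices, such that the hyperplanes meeting the interior of any one of them have measure at most $1/r$. The version for measures follows from the finite version by taking a $1/(2r)$-approximation.

**Lemma 6.8.** *Put $\theta_0=16^{-D'}/9$. For each $\theta\in(0,1]$, we have $N(\theta_0\theta)\le C_\theta N(\theta)^{3/4}$.*

*Proof.* Let $N=N(\theta)$. Take a set $Q$ with $\sigma(Q)\ge\theta$ and a partition $V$ of $Q$ into $N$ flat sets. Condition on $b\in Q$. Constants in this proof may depend on $\theta$.

*Step 1: choosing reference vectors.* Let $k(a)$ be the box containing $a'$, and put
$$\alpha(y,k)=\Pr[\langle a,y\rangle\le\tau\mid k(a)=k],$$
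with value $0$ for boxes of probability zero.

Given that $b$ lies in a part $T$, the vector $a$ has inner product at most $\tau$ with all of $T$, by (3). Given only $k(a)=k$, this event has probability at most $\alpha(y,k)$ for every $y\in T$. A law carried by an event of probability $\alpha$ has relative entropy at least $\log(1/\alpha)$. With Lemma 6.6, this gives
$$\mathbb E\log\frac1{\alpha(b,k(a))}\le I(V;a\mid k(a))\le I(V;a)\le\rho'\log N+2/\theta .$$

Let $h=\lceil e^{4/\theta}N^{2\rho'}\rceil$. Call a box $k$ *good for $y$* if $\alpha(y,k)\ge1/h$. By Markov's inequality, $k(a)$ is good for $b$ with probability at least $1/2$. So with probability at least $1/3$, the point $b$ is *regular*, meaning that its good boxes have $\pi_b$-measure at least $1/4$.

Draw boxes $k_1,\dots,k_{D'}$ independently from $\pi$. For each $i$, draw $h$ independent *references* from the law of $a$ given $k(a)=k_i$. If a box has probability zero, the experiment fails. It *succeeds for $y$* if, for every $i$, both of the following hold:

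- The point $c_{k_i}$ is at distance more than $1/\kappa$ from the span of $c_{k_1},\dots,c_{k_{i-1}}$.
- Some reference $x$ of $k_i$ has $\langle x,y\rangle\le\tau$.

Fix a regular $y$. By (A3), given the earlier draws, index $i$ succeeds with probability at least $(\frac14-\frac1{32}-\frac1{32})(1-\frac1e)\ge\frac1{16}$. Hence we can fix an outcome that succeeds on a set $Q_1\subseteq Q$ with $\sigma(Q_1)\ge16^{-D'}\theta/3$.

*Step 2: reducing the dimension to $m$.* Fix $b_*\in P$. Write $v(y)=v(b_*,y)$ and $q(x)=x''+L_{b_*}^{\mathsf T}x'$. For all $x\in X$ and $y\in P$,
$$\langle x,y\rangle=\langle x',v(y)\rangle+\langle q(x),y''\rangle,\qquad\|v(y)\|\le t.\tag{5}$$
For a reference $x$ of $k_i$, replacing $x'$ by $c_{k_i}$ changes the right side by at most $t/\Lambda=\tau$.

For $y\in Q_1$, let $x_i$ be the reference of $k_i$ that minimizes $\langle q(x),y''\rangle$, with ties broken by index. Then
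$$-\tau\le\langle c_{k_i},v(y)\rangle+\langle q(x_i),y''\rangle\le2\tau\qquad(1\le i\le D').\tag{6}$$
The upper bound follows by comparing $x_i$ with a reference that has $\langle x,y\rangle\le\tau$. The lower bound follows from $\langle x_i,y\rangle\ge0$. This is the essential use of non-negativity.

Let $V_1$ partition $Q_1$ according to $(x_1,\dots,x_{D'})$. This tuple is determined by the signs of at most $D'h^2$ linear forms in $y''\in\mathbb R^m$. So the number of parts is
$$N_1\le(2D'h^2+1)^m=O(N^{4m\rho'})=O(N^{1/2}).$$

The vectors $c_{k_i}$ have norm at most $1$ and determinant at least $\kappa^{-D'}$ in absolute value. Solving (6) shows that, on each part, $v(y)$ is within $C_1\tau$ of a fixed linear function of $y''$, for a constant $C_1\ge1$. By (5), for each part and each $x\in X$ there is a linear form $\ell_x$ on $\mathbb R^m$ with
$$|\langle x,y\rangle-\ell_x(y'')|\le C_1\tau\quad\text{for all }y\text{ in the part.}\tag{7}$$

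*Step 3: cutting in $\mathbb R^m$.* From now on, condition on $b\in Q_1$. For each part of $V_1$, apply the cutting lemma to the hyperplanes $\{\ell_a=2C_1\tau\}$, with $a$ drawn given that $b$ lies in the part. Assign each point $y$ of the part to a simplex containing $y''$. This refines $V_1$ to a partition $V_2$ with $N_2=O(N_1r^m)$ parts.

Call $(a,b)$ *crossed* if the hyperplane of $a$ meets the interior of the simplex of $b$, and let $p$ be the probability of this event. For any fixed simplex, the crossing probability given only $V_1$ is at most $1/r$. Together with Lemma 6.6, this gives
$$p\log r-\log2\le I(V_2;a\mid V_1)\le I(V_2;a)\le\rho'\log N_1+m\rho'\log r+C_2$$
for a constant $C_2\ge0$. Choose $\log r=4\rho'\log N_1+4(C_2+1)$. Then $p\le1/4+1/8\le1/2$, and
$$N_2=O(N_1^{1+4m\rho'})=O(N_1^{3/2})=O(N^{3/4}).$$

Suppose $(a,b)$ is not crossed. Since $\langle a,b\rangle=0$, (7) gives $\ell_a(b'')\le C_1\tau$. Hence $\ell_a\le2C_1\tau$ on the whole simplex. By (7) again, $\langle a,y\rangle\le3C_1\tau$ for all $y$ in the part of $V_2$ that contains $b$.

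Let $Q_2\subseteq Q_1$ consist of the points $b$ for which $(a,b)$ is uncrossed with conditional probability at least $1/4$. Since $p\le1/2$, we have $\sigma(Q_2)\ge\sigma(Q_1)/3\ge\theta_0\theta$.

Take $b\in Q_2$ and any $y$ in the same part of $V_2$. By (A3), some uncrossed $a\in W_b$ satisfies $|\langle a',v(b,y)\rangle|\ge\|v(b,y)\|/\kappa$. By (3), the left side equals $\langle a,y\rangle$. Thus $\|v(b,y)\|\le3\kappa C_1\tau$.

So $V_2$ divides $Q_2$ into $O(N^{3/4})$ sets of spread at most $3\kappa C_1\tau$. Lemma 6.7 splits each of them into $O(1)$ flat sets. ∎

*Completion of the proof of Theorem 6.1.* Apply Lemma 6.8 $i$ times, starting from $\theta=1$, and use both inequalities in (4). This gives
$$\eta'\log\Lambda\le\rho'(3/4)^iD^2\log(1+8\Lambda)+C_i,$$
where $C_i$ does not depend on $\Lambda$. Fix $i$ with $\rho'(3/4)^iD^2<\eta'$ and let $\Lambda\to\infty$. The inequality fails, so $m\le\sqrt D$ is impossible as well. ∎

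## 7 Transforming Hopcroft's Problem

*Proof of Theorem 1.3.* We combine the tensor lift used by Williams [22] with padding as in Rohatgi [17]. Map each vector $x$ of the first set to $(x\otimes x,1)$, and each vector $y$ of the second set to $(-2\,y\otimes y,1)$. Add $n$ copies of the origin to both sides.

The inner product of two images is $1-2\langle x,y\rangle^2$. It equals $1$ for an orthogonal pair and is negative otherwise. The sum of the squared norms of all points is fixed, so an optimal RMS matching maximizes the sum of the inner products of its edges. Any image can be matched to a copy of the origin. The maximum is therefore positive exactly when an orthogonal pair exists.

A common translation makes all coordinates non-negative without changing any cost. ∎
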